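# A weakly infinite-dimensional continuum of stable cohomotopy dimension two without property C

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite-dimensional metric continuum $X$ whose stable cohomotopy dimension is $2$. All finite powers of $X$ are weakly infinite-dimensional, and are even $m$-$C$-spaces for every $m$. Yet no subspace of $X$ of positive dimension has property $C$. In particular, weak infinite-dimensionality does not imply property $C$ for compact metric spaces.

## 1. Introduction

A *compactum* is a compact metrizable space. A space $X$ is *weakly infinite-dimensional* if, for every sequence $(A_i,B_i)$ of pairs of disjoint closed sets, there are partitions between $A_i$ and $B_i$ with empty intersection.

The space $X$ is a *$C$-space* if, for every sequence of open covers $\mathcal U_i$, there are disjoint open families $\mathcal V_i$ refining $\mathcal U_i$ such that $\bigcup_i\mathcal V_i$ covers $X$ [Ha, AG]. It is an *$m$-$C$-space* if this holds whenever each $\mathcal U_i$ has at most $m$ members [F]. For separable metric spaces,

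$$\text{countable-dimensional}\Rightarrow C\Rightarrow\cdots\Rightarrow 3\text{-}C\Rightarrow 2\text{-}C\Leftrightarrow\text{weakly infinite-dimensional}.$$

Put $QS^d=\Omega^\infty\Sigma^\infty S^d$. The *stable cohomotopy dimension* $\dim_{\mathbb S}X$ is the least $d$ such that every map from a closed subset of $X$ to a CW model of $QS^d$ extends over $X$ [D2, D3]. It satisfies $\dim_{\mathbb Z}X\le\dim_{\mathbb S}X\le\dim X$.

### Previous results

*Property $C$.* R. Pol [P] constructed a weakly infinite-dimensional compactum that is not countable-dimensional. His example is a $C$-space. Whether every weakly infinite-dimensional compactum is a $C$-space is a long-standing problem. Borst announced a counterexample in a preprint [Bo], cited for instance in [Ba]. I have not seen that preprint and know of no published version. Later literature lists the problem as open [S, §4].

*Cohomological dimension.* Dranishnikov [D1] constructed an infinite-dimensional compactum with $\dim_{\mathbb Z}\le3$, and Dydak and Walsh [DW] constructed one with $\dim_{\mathbb Z}=2$. By a theorem of Ancel [An], such compacta are never $C$-spaces. To my knowledge, none was known to be weakly infinite-dimensional, and it was not known whether $\dim_{\mathbb S}=\dim$ for all compacta. A large-scale version of the latter question is [D3, Problem 9].

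*Hereditary infinite-dimensionality.* Henderson [He] constructed an infinite-dimensional compactum with no closed subset of finite positive dimension. Walsh [W1] constructed one with no such subset at all. Their examples are not weakly infinite-dimensional.

### New results

**Theorem A.** *There is a nondegenerate metric continuum $X$ with the following properties.*

1. *$\dim_{\mathbb S}X=\dim_{\mathbb Z}X=2$.*
2. *Every finite power of $X$ is an $m$-$C$-space for every $m\ge2$. In particular, it is weakly infinite-dimensional.*
3. *No subspace of $X$ of positive dimension is a $C$-space. In particular, $X$ is not a $C$-space, and each nonempty subspace of $X$ has dimension $0$ or $\infty$.*

Thus even the conjunction of all the properties $m$-$C$ does not imply $C$. The value $2$ is optimal, since $\dim_{\mathbb Z}X\le1$ implies $\dim X\le1$. Part 2 rests on a general theorem.

**Theorem B.** *A compactum of finite stable cohomotopy dimension is an $m$-$C$-space for every $m\ge 2$.*

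Ancel's theorem says that cell-like maps onto $C$-compacta do not raise dimension. This fails for weakly infinite-dimensional images.

**Corollary C.** *There is a cell-like map of $S^5$ onto a compactum that is infinite-dimensional and weakly infinite-dimensional.*

### Method and credit

We use the key idea of Cencelj, Dydak, Smrekar, Vavpetič and Virk [CDSVV, Lemma 2.3 and Theorem 3.2], which builds on [DW] and on Levin [L1]. Theorems of Sullivan-conjecture type make certain complexes $K$ invisible to a finite complex $L$ with finite homotopy groups. One can then solve all extension problems for $K$ while keeping a map to $L$ essential. In [CDSVV] this is used to study quasi-finite complexes. We apply it to $K=QS^2$.

As I recall it, the link between stable cohomotopy dimension and weak infinite-dimensionality goes back to Dranishnikov, so I claim no novelty for the case $m=2$ of Theorem B. The general case comes from relating $m$-element covers to stage $m-1$ of the Goodwillie tower of the identity.

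The existence of a weakly infinite-dimensional compactum without property $C$ needs only Sections 2–4 and Proposition 5.1.

## 2. Stable cohomotopy dimension

Let $X$ be a compactum and $W$ a nonempty space of CW homotopy type. Write $X\tau W$ if the restriction $[X,W]\to[A,W]$ is onto for every closed $A\subset X$. If $W$ is a CW complex or an ANR, this is the usual extension property, by Borsuk's homotopy extension theorem. The relation $X\tau W$ passes to closed subsets of $X$.

We often use *continuity*: $[\varprojlim X_i,W]=\varinjlim[X_i,W]$ for an inverse sequence of compacta.

A spectrum $\mathbf E$ defines a continuous (Čech) cohomology theory on compact pairs, with $\mathbf E^0(X)=[X,\Omega^\infty\mathbf E]$. The group $\mathbf E^n(X,A)$ depends only on $U=X\setminus A$ and is written $\mathbf E^n_c(U)$. For the sphere spectrum we write $\pi^n$, so $\pi^n(X)=[X,QS^n]$.

**Lemma 2.1.** *For $d\ge0$, we have $X\tau QS^d$ if and only if $\pi^n_c(U)=0$ for all $n>d$ and all locally closed $U\subset X$. For the "if" direction, it suffices to consider $n=d+1$ and open $U$.*

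*Proof.* The "if" direction follows from the exact sequence
$$\pi^d(X)\to\pi^d(A)\to\pi^{d+1}_c(X\setminus A).$$

Suppose $X\tau QS^d$. We first show that $\pi^n(A)=0$ for all closed $A$ and all $n>d$. Otherwise take the least $n>d$ for which there are a closed $A$ and a nonzero $\alpha\in\pi^n(A)$. By continuity there is a minimal closed $F\subset A$ with $\alpha|_F\ne0$. Since $\pi^n(\mathrm{pt})=0$, we can write $F=F_1\cup F_2$ with $F_1,F_2$ proper closed subsets.

By Mayer–Vietoris, $\alpha|_F=\delta\beta$ for some $\beta\in\pi^{n-1}(F_1\cap F_2)$. The class $\beta$ extends over $F_1$: this is the hypothesis if $n-1=d$, and $\beta=0$ otherwise. Hence $\delta\beta=0$, a contradiction.

Now write $U=A\setminus B$ with $B\subset A$ closed in $X$. For $n>d$, the map $\pi^{n-1}(A)\to\pi^{n-1}(B)$ is onto and $\pi^n(A)=0$. So $\pi^n(A,B)=0$. ∎

**Lemma 2.2.** *Let $X,Y$ be compacta with $\dim_{\mathbb S}X\le d$ and $\dim_{\mathbb S}Y\le e$.*

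(a) *If $\mathbf E$ is a spectrum with $\pi_i\mathbf E=0$ for $i<d$, then $X\tau\Omega^\infty\mathbf E$. In particular, $\dim_{\mathbb Z}X\le d$.*

(b) *$\dim_{\mathbb S}(X\times Y)\le d+e$.*

*Proof.* Let $U\subset X$ be open. Write its one-point compactification as an inverse limit of pointed compact polyhedra $P_j$. Let $D(U)$ be the homotopy colimit of the Spanier–Whitehead duals of the $P_j$. By continuity,
$$\mathbf E^n_c(U)=\pi_{-n}(D(U)\wedge\mathbf E).$$
Lemma 2.1 says that $\pi_iD(U)=0$ for $i<-d$.

In (a), the spectrum $D(U)\wedge\mathbf E$ therefore has no negative homotopy groups. So $\mathbf E^1_c(U)=0$, and $\mathbf E^0(X)\to\mathbf E^0(X\setminus U)$ is onto.

For (b), let $V\subset Y$ be open. Then
$$\pi^n_c(U\times V)=\pi_{-n}(D(U)\wedge D(V))=0\qquad(n>d+e).$$
Intersections of open rectangles are open rectangles. By Mayer–Vietoris and induction on the number of rectangles, the same vanishing holds for finite unions of open rectangles. By continuity it holds for all open subsets of $X\times Y$. Now apply Lemma 2.1. ∎

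## 3. The construction

Fix the Moore space $L=S^3\cup_2e^4$. It is a $2$-connected finite complex, and all its homotopy groups are finite by Serre's theorem. A map to $L$ is *essential* if it is not null-homotopic.

Call a connected space $K$ of CW type *$L$-acyclic* if $\operatorname{Map}_*(K,L)$ is weakly contractible. Equivalently, the inclusion of constant maps $L\to\operatorname{Map}(K,L)$ is a weak equivalence.

The next lemma is a special case of a theorem of McGibbon [Mc]; see [CDSVV, Lemma 2.3(2)]. We recall how it follows from Miller's theorem.

**Lemma 3.1.** *$QS^2$ is $L$-acyclic.*

*Proof.* We use three facts.

* If $G$ is a locally finite group, then $BG$ is $L$-acyclic (Miller [Mi]).
* A map inducing isomorphisms on cohomology with all finite coefficient groups induces a weak equivalence on $\operatorname{Map}_*(-,L)$. This follows from the Postnikov tower of $L$.
* In a fibration of connected spaces with $L$-acyclic fibre, the total space is $L$-acyclic if and only if the base is (the Zabrodsky lemma; see [CDSVV, Lemma 2.1]).

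The Barratt–Priddy map $B\Sigma_\infty\to Q_0S^0$ is a homology equivalence [BP]. The map $B(\mathbb Q/\mathbb Z)\to K(\mathbb Z,2)$ has fibre $K(\mathbb Q,1)$, so it is an isomorphism on cohomology with finite coefficients. By the first two facts, $Q_0S^0$ and $K(\mathbb Z,2)$ are $L$-acyclic.

Write $\langle n\rangle$ for the $n$-connected cover. Apply the third fact in turn to the fibration sequences
$$Q_0S^0\to *\to (QS^1)\langle1\rangle,\qquad (QS^1)\langle1\rangle\to *\to (QS^2)\langle2\rangle,$$
$$(QS^2)\langle2\rangle\to QS^2\to K(\mathbb Z,2).$$
This proves the lemma. ∎

Fix a countable simplicial complex $K\simeq QS^2$.

**Lemma 3.2.** *Let $P$ be a compact polyhedron, $u:P\to L$ an essential map, $N\subset P$ a compact subpolyhedron, and $g:N\to K$ a PL map. There are a compact polyhedron $P'$, a PL map $p:P'\to P$, and a map $g':P'\to K$ such that $up$ is essential and $g'=gp$ on $p^{-1}(\operatorname{int}N)$.*

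*Proof.* Put $C=P\setminus\operatorname{int}N$ and $D=N\cap C$. Let $\Gamma\cong N$ be the graph of $g$. Exhaust $K$ by finite subcomplexes $K_1\subset K_2\subset\cdots$ with $g(N)\subset K_1$. Inside $P\times K$ define
$$E=\Gamma\cup(C\times K),\qquad E_j=\Gamma\cup(C\times K_j).$$
The $E_j$ are compact polyhedra and $E$ is their colimit. Let $p:E\to P$ and $g':E\to K$ be the projections. Then $g'=gp$ over $\operatorname{int}N$.

We have $P=N\cup_DC$ and $E=N\cup_D(C\times K)$. Hence
$$\operatorname{Map}(P,L)=\operatorname{Map}(N,L)\times_{\operatorname{Map}(D,L)}\operatorname{Map}(C,L),$$
$$\operatorname{Map}(E,L)=\operatorname{Map}(N,L)\times_{\operatorname{Map}(D,L)}\operatorname{Map}(C\times K,L).$$
Both are homotopy pullbacks, because $D\subset N$ is a cofibration. By Lemma 3.1, the map
$$\operatorname{Map}(C,L)\to\operatorname{Map}(C,\operatorname{Map}(K,L))=\operatorname{Map}(C\times K,L)$$
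is a weak equivalence. So $p^*:\operatorname{Map}(P,L)\to\operatorname{Map}(E,L)$ is a weak equivalence, and $up$ is essential on $E$.

Consider Milnor's exact sequence of pointed sets, based at the constant map:
$$*\to{\varprojlim}^1\,\pi_1\operatorname{Map}(E_j,L)\to[E,L]\to\varprojlim\,[E_j,L].$$
Each group $\pi_1\operatorname{Map}(E_j,L)$ is finite, since $E_j$ is a finite complex and $L$ has finite homotopy groups. So the $\varprojlim^1$ term is trivial. Therefore $up$ is essential on some $E_j$. Take $P'=E_j$. ∎

**Theorem 3.3.** *There is a compactum $X_0$ with $\dim_{\mathbb S}X_0\le2$ and $\dim X_0>2$.*

*Proof.* We build triangulated compact polyhedra $P_0\leftarrow P_1\leftarrow\cdots$ with PL bonding maps $p^s_i:P_s\to P_i$. We start with $P_0=L$ and keep every $p^s_0$ essential.

A *task of level $i$* is a pair $(N,g)$, where $N$ is a subcomplex of an iterated barycentric subdivision of $P_i$ and $g:N\to K$ is simplicial. Each level has countably many tasks. By a diagonal enumeration, arrange that step $s$ treats one task of level at most $s$, and that every task is eventually treated.

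If step $s$ treats the task $(N,g)$ of level $i$, obtain $P_{s+1}\to P_s$ by applying Lemma 3.2 to $P_s$, the map $p^s_0$, the subpolyhedron $(p^s_i)^{-1}(N)$, and the map $gp^s_i$.

Let $X_0=\varprojlim P_i$, with projections $p_i$. For each task $(N,g)$ of level $i$, there is then a map $X_0\to K$ that agrees with $gp_i$ on $p_i^{-1}(\operatorname{int}N)$.

Let $A\subset X_0$ be closed and let $f:A\to K$ be a map. By continuity, $f\simeq g_0p_i|_A$ for some $i$ and some $g_0:p_i(A)\to K$. Extend $g_0$ over a neighbourhood and use simplicial approximation. This gives a task $(N,g)$ of level $i$ with $p_i(A)\subset\operatorname{int}N$ and $f\simeq gp_i|_A$. Hence $f$ extends over $X_0$, and $\dim_{\mathbb S}X_0\le2$.

By continuity, $p_0:X_0\to L$ is essential. Every map from a compactum of dimension at most $2$ to a $2$-connected complex is null-homotopic. So $\dim X_0>2$. ∎

## 4. Weak infinite-dimensionality

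We first prove the case $m=2$ of Theorem B directly, in a uniform form.

**Proposition 4.1.** *Let $\dim_{\mathbb S}X\le d$, where $d\ge1$, and put $n=d+1$. Given $n$ pairs $(A_i,B_i)$ of disjoint closed subsets of $X$, there is an integer $k$ with the following property. After adding any $k$ further pairs, the resulting $n+k$ pairs have partitions with empty intersection. In particular, $X$ is weakly infinite-dimensional.*

*Proof.* Let $I=[-1,1]$. For each pair choose $f_i:X\to I$ equal to $-1$ on $A_i$ and to $1$ on $B_i$. Put $F=(f_1,\dots,f_n)$ and $A=F^{-1}(\partial I^n)$. Let $\iota_r$ generate $\pi^r(I^r,\partial I^r)\cong\mathbb Z$. By Lemma 2.1, $F^*\iota_n=0$ in $\pi^n(X,A)$.

Embed $X$ in $I^n\times I^{\mathbb N}$ with first coordinate $F$. Then $X$ is the intersection of a decreasing sequence of sets, each the product of a compact polyhedron in some $I^n\times I^j$ with the remaining factors. By continuity, $F$ factors as
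$$(X,A)\xrightarrow{\ \rho\ }(P,R)\xrightarrow{\ F'\ }(I^n,\partial I^n),$$
where $(P,R)$ is a compact polyhedral pair and $F'^*\iota_n=0$.

Choose $k\ge\max(1,\dim P)$. Put $T=(R\times I^k)\cup(P\times\partial I^k)$ and
$$\Phi=F'\times\mathrm{id}:(P\times I^k,T)\to(I^{n+k},\partial I^{n+k}).$$
Up to sign, $\Phi^*\iota_{n+k}$ is the $k$-fold suspension of $F'^*\iota_n$, so it is zero. Up to sign it is also the coboundary of the stable class of
$$\Phi|_T:T\to\partial I^{n+k}\cong S^{d+k}.$$
That stable class therefore extends over $P\times I^k$.

We have $\dim(P\times I^k)\le2(d+k)-2$. By Freudenthal's theorem, stable and unstable classes of maps to $S^{d+k}$ coincide, both on $P\times I^k$ and on $T$. So $\Phi|_T$ extends to a map $\Psi:P\times I^k\to\partial I^{n+k}$.

Given $k$ further pairs, define
$$G(x)=\Psi\bigl(\rho(x),f_{n+1}(x),\dots,f_{n+k}(x)\bigr).$$
If $x\in A_i\cup B_i$ with $i\le n+k$, the argument of $\Psi$ lies in $T$, so the $i$th coordinate satisfies $G_i(x)=f_i(x)$. Hence $G_i^{-1}(0)$ is a partition between $A_i$ and $B_i$. These partitions have empty intersection, because $G$ omits the origin. ∎

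## 5. Failure of property C

A map of compacta is *cell-like* if its fibres are nonempty and of trivial shape. Equivalently, once the domain is embedded in an ANR, each neighbourhood of a fibre contains a smaller neighbourhood that is contractible in it.

The Edwards–Walsh theorem [W2] states that a compactum with $\dim_{\mathbb Z}\le n$ is the image of a compactum of dimension at most $n$ under a cell-like map. The following consequence is due to Ancel [An]. We include a proof.

**Proposition 5.1.** *If a compactum $X$ is a $C$-space and $\dim_{\mathbb Z}X\le n$, then $\dim X\le n$.*

*Proof.* Take a cell-like map $r:Z\to X$ with $\dim Z\le n$, and embed $Z$ in a Euclidean space. Let $A\subset X$ be closed and $f:A\to S^n$ a map. The map $fr$ extends from $r^{-1}(A)$ over $Z$, and then to a map $g:O\to S^n$ on an open neighbourhood $O$ of $Z$. The set
$$W_1=\{(x,z)\in X\times O:\ x\notin A\ \text{ or }\ g(z)\ne-f(x)\}$$
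is an open neighbourhood of $\Gamma=\{(r(z),z):z\in Z\}$.

It suffices to find a section $x\mapsto(x,s(x))$ of $W_1\to X$. Indeed, then $gs|_A\simeq f$, so $f$ extends over $X$.

Suppose an open neighbourhood $W_i$ of $\Gamma$ is given. Since $r$ is cell-like, there is a finite open cover $\mathcal U_i$ of $X$, together with open sets $G_U\subset G'_U\subset O$ for $U\in\mathcal U_i$, such that
$$r^{-1}(\overline U)\subset G_U,\qquad G_U\text{ is contractible in }G'_U,\qquad U\times G'_U\subset W_i.$$
Define the next open neighbourhood of $\Gamma$ by
$$W_{i+1}=W_i\setminus\bigcup_{U\in\mathcal U_i}\overline U\times(O\setminus G_U).$$

By property $C$ and compactness, $X=V_1\cup\dots\cup V_k$, where $V_i$ is the union of a disjoint open family refining $\mathcal U_i$. Over $V_i$, the contractions give a fibrewise homotopy $H_i$ from the inclusion $W_{i+1}\to W_i$ to a map that factors through a section $c_i:V_i\to W_i$.

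We show by downward induction that $W_i$ has a section over $V_i\cup\dots\cup V_k$. For $i=k$ use $c_k$. Suppose $\sigma$ is a section of $W_{i+1}$ over $V'=V_{i+1}\cup\dots\cup V_k$. Choose $\lambda:V_i\cup V'\to[0,1]$ equal to $0$ near $V'\setminus V_i$ and to $1$ near $V_i\setminus V'$. Use $H_i(\sigma(x),\lambda(x))$ on $V_i\cap V'$, use $\sigma$ on $V'\setminus V_i$, and use $c_i$ on $V_i\setminus V'$. This defines a continuous section. The case $i=1$ finishes the proof. ∎

By Lemma 2.2(a) and Proposition 5.1, the compactum $X_0$ of Theorem 3.3 is not a $C$-space. By Proposition 4.1, it is weakly infinite-dimensional.

The next lemma uses the Cantor-set diagonal argument familiar from constructions of hereditarily infinite-dimensional spaces; compare [W1, L2, F].

**Lemma 5.2.** *A compactum $Y$ that is not a $C$-space contains a nondegenerate continuum in which every $C$-subspace has dimension at most $0$.*

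*Proof.* We use the fact that disjoint relatively open subsets of a subspace of a metric space extend to disjoint open subsets of the whole space.

Choose a sequence of finite open covers witnessing the failure of property $C$. Reindex it as $\mathcal U_0$ and $\mathcal U_{a,i}$, for $a,i\ge1$. Let $B_1,B_2,\dots$ be a base of nonempty open sets. Enumerate the pairs $(B,B')$ of basic sets with $\overline B\subset B'$. For the $a$th pair choose $f_a:Y\to[0,1]$ equal to $0$ on $B$ and to $1$ off $B'$.

Fix $a$. A *code* is a sequence $c=(c_i)_{i\ge1}$ of functions $c_i:\mathbb N\to\mathcal U_{a,i}\sqcup\{*\}$ such that:

* $B_l\subset c_i(l)$ whenever $c_i(l)\ne*$;
* $B_l\cap B_{l'}=\emptyset$ whenever $c_i(l)$ and $c_i(l')$ are distinct members of $\mathcal U_{a,i}$.

Put $V_{i,U}(c)=\bigcup\{B_l:c_i(l)=U\}$. Every system of open sets $V_{i,U}\subset U$ that is disjoint for each fixed $i$ arises from a code in this way.

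The codes form a closed subset of a countable product of finite sets. We may therefore identify them with a compact set $\mathcal C_a\subset(0,1)$. The sets
$$\{y\in f_a^{-1}(\mathcal C_a):\ y\in V_{i,U}(f_a(y))\},\qquad U\in\mathcal U_{a,i},$$
are open in $f_a^{-1}(\mathcal C_a)$, and they are disjoint for each fixed $i$. Extend them to a disjoint open family $\mathcal V_{a,i}$ in $Y$ refining $\mathcal U_{a,i}$.

Let $R$ be the compact set of points covered by none of the families $\mathcal V_{a,i}$, for $a,i\ge1$. If $\dim R\le0$, then $R$ is covered by a disjoint open family refining $\mathcal U_0$. This contradicts the choice of the covers. So $R$ contains a nondegenerate continuum.

Let $S\subset R$ be a $C$-space, and fix $a$. There is a code $c\in\mathcal C_a$ such that the sets $V_{i,U}(c)$ cover $S$. A point $y\in S$ with $f_a(y)=c$ would be covered by some $\mathcal V_{a,i}$, which is impossible. Hence $\{y\in S:f_a(y)<c\}$ is clopen in $S$, and it lies between $S\cap B$ and $S\cap B'$. As $a$ varies, these sets form a base of $S$. So $\dim S\le0$. ∎

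## 6. Proof of Theorem B

We need the following standard fact of extension theory.

**Lemma 6.1.** *Let $F\to W\xrightarrow{p}B$ be a Hurewicz fibration of spaces of CW type, with $B$ path-connected. If $X\tau F$ and $X\tau B$, then $X\tau W$.*

*Proof.* Let $f:A\to W$ be a map, with $A\subset X$ closed. After a homotopy, $f$ extends over a closed neighbourhood of $A$. After a further homotopy, it is a lift over that neighbourhood of a map $g:X\to B$. Cover $X$ by finitely many closed sets $C_j$ having closed neighbourhoods $N_j$ on which $g$ is null-homotopic.

Suppose $f'$ lifts $g$ over a closed neighbourhood $N'$ of a closed set $A'$. Over $N_j$, the pulled-back fibration is fibre homotopy equivalent to $N_j\times F$. Since $X\tau F$, there are a lift $f''$ over $N_j$ and a vertical homotopy $H_t$ from $f'$ to $f''$ over $N'\cap N_j$.

Choose $\lambda:X\to[0,1]$ equal to $0$ near $A'$ and to $1$ off $\operatorname{int}N'$. Use $f'$ on $\lambda^{-1}(0)$, use $H_{\lambda(x)}(x)$ on $N'\cap N_j$, and use $f''$ on $N_j\setminus\operatorname{int}N'$. This is a lift over a closed neighbourhood of $A'\cup C_j$, and it is unchanged on $A'$. Induction on $j$ finishes the proof. ∎

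Fix $m\ge2$. Let $M=\{1,\dots,m\}$ be discrete, and let $\Delta$ be the simplex with vertex set $M$. For $t\in\Delta$, let $|t|\subset M$ be the set of vertices at which $t$ has a positive coordinate.

For a nonempty finite simplicial complex $J$, let $T^k(J)$ be the space of maps
$$\varphi:\Delta^{\times k}\to J*M^{*k}\quad\text{such that}\quad\varphi(t_1,\dots,t_k)\in J*|t_1|*\dots*|t_k|.$$
Here $*$ denotes the join and $T^0(J)=J$. Define $b:T^k(J)\to T^{k+1}(J)$ by
$$(b\varphi)(t_1,\dots,t_{k+1})=\varphi(t_2,\dots,t_{k+1}),$$
using the inclusion of joins that omits the first copy of $M$. A subcomplex $J'\subset J$ gives inclusions $T^k(J')\subset T^k(J)$, and these commute with $b$.

Each $T^k(J)$ is a metrizable ANR. To see this, let $A$ be closed in a metrizable space. A map $A\to T^k(J)$ is a map on $A\times\Delta^{\times k}$ that sends $A\times\Theta$ into a prescribed subcomplex for each face $\Theta$ of $\Delta^{\times k}$. These subcomplexes are ANRs and increase with $\Theta$. So we can extend to a neighbourhood of $A$ one face at a time, in order of increasing dimension, shrinking the neighbourhood at each step.

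**Lemma 6.2.** *Let $\dim_{\mathbb S}X\le d$ with $d\ge2$, and let $J$ be $(d-1)$-connected. For every closed $A\subset X$ and every map $h:A\to T^k(J)$, there is $l$ such that $b^lh:A\to T^{k+l}(J)$ extends over $X$.*

*Proof.* Choose a base vertex in $J$. For a homotopy functor $F$, Goodwillie [G, §1] defines
$$(T_{m-1}F)(J)=\operatorname*{holim}_{\emptyset\ne U\subset M}F(J*U).$$
Stage $m-1$ of the Taylor tower of $F$ is the homotopy colimit of $F\to T_{m-1}F\to T_{m-1}^2F\to\cdots$.

The nerve of the poset of nonempty subsets of $U$ is the barycentric subdivision of the face $\Delta_U$ of $\Delta$. So, when the maps of the diagram are embeddings, the homotopy limit is the space of maps $\Delta\to F(J*M)$ that send each $\Delta_U$ into $F(J*U)$. Iterating gives
$$T^k(J)=(T_{m-1}^k\mathrm{Id})(J),$$
and Goodwillie's connecting maps are the maps $b$.

Write $\mathcal P_r(J)$ for stage $r$ of the Taylor tower of the identity. We have shown that the telescope of the spaces $T^k(J)$ is $\mathcal P_{m-1}(J)$. In the same way each $\mathcal P_r(J)$ is a telescope of ANRs, so it has CW type.

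The space $\mathcal P_0(J)$ is contractible. For $r\ge1$, the homotopy fibre of $\mathcal P_r(J)\to\mathcal P_{r-1}(J)$ is weakly equivalent to
$$\Omega^\infty\bigl((\mathbf C_r\wedge J^{\wedge r})_{h\Sigma_r}\bigr),$$
where $\mathbf C_r$ is nonequivariantly a wedge of $(r-1)!$ sphere spectra of dimension $1-r$ ([J]; [G, Introduction and §8]). This fibre has CW type [Mn].

Since $J$ is $(d-1)$-connected and homotopy orbits preserve connectivity, the displayed spectrum has no homotopy below degree $rd+1-r$. This number is at least $d$. Lemmas 2.2(a) and 6.1, with induction on $r$, give $X\tau\mathcal P_{m-1}(J)$.

Thus $h$ extends up to homotopy in the telescope. By compactness, the extension and the homotopy lie in a finite subtelescope. So some $b^lh$ extends up to homotopy in $T^{k+l}(J)$. That space is an ANR, so $b^lh$ itself extends. ∎

*Proof of Theorem B.* Choose $d\ge2$ with $\dim_{\mathbb S}X\le d$, and put $q=d+1$. Let $\mathcal U_i=\{U_{i,1},\dots,U_{i,m}\}$, for $i\ge1$, be open covers of $X$. Partitions of unity give maps $f_i:X\to\Delta$ such that $j\in|f_i(x)|$ implies $x\in U_{i,j}$.

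Order the $q$-tuples $\sigma=(S_1,\dots,S_q)$ of nonempty subsets of $M$ by coordinatewise inclusion. Put
$$J_\sigma=S_1*\dots*S_q,\qquad\sigma(x)=(|f_1(x)|,\dots,|f_q(x)|),\qquad X_\sigma=\{x:\sigma(x)\le\sigma\}.$$
Each $X_\sigma$ is closed. Each $J_\sigma$ is a join of $d+1$ nonempty sets, so it is $(d-1)$-connected.

List the tuples as $\sigma_1,\sigma_2,\dots$, with smaller tuples before larger ones. The sets
$$Y_a=X_{\sigma_1}\cup\dots\cup X_{\sigma_a}=\{x:\sigma(x)\in\{\sigma_1,\dots,\sigma_a\}\}$$
are closed. We claim that for each $a$ there are an integer $k$ and a map $h:Y_a\to T^k(M^{*q})$ with
$$h(x)\in T^k(J_{\sigma(x)})\quad\text{for all }x\in Y_a.\tag{1}$$

Start with $Y_0=\emptyset$. Given $h$ on $Y_a$, let $\sigma=\sigma_{a+1}$. By (1), $h$ maps $Y_a\cap X_\sigma$ into $T^k(J_\sigma)$. Replacing $h$ by $b^lh$ and $k$ by $k+l$ preserves (1). By Lemma 6.2, after such a replacement $h|_{Y_a\cap X_\sigma}$ extends to a map $X_\sigma\to T^k(J_\sigma)$. Every point $x\in X_\sigma\setminus Y_a$ has $\sigma(x)=\sigma$, so (1) holds on $Y_{a+1}$. This proves the claim.

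We thus obtain $h$ on all of $X$. Define $s:X\to M^{*(q+k)}$ by
$$s(x)=h(x)\bigl(f_{q+1}(x),\dots,f_{q+k}(x)\bigr).$$
By (1) and the definition of $T^k$,
$$s(x)\in|f_1(x)|*\dots*|f_{q+k}(x)|.\tag{2}$$

For $i\le q+k$, let $V_{i,j}$ be the set of $x$ for which $s(x)$ has a positive barycentric coordinate at vertex $j$ of the $i$th copy of $M$. These open sets cover $X$, and $V_{i,j}\subset U_{i,j}$ by (2). For fixed $i$ they are disjoint, because no simplex of the join has two vertices in the same copy of $M$. So $X$ is an $m$-$C$-space. ∎

## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* The compactum $X_0$ of Theorem 3.3 is not a $C$-space, as noted after Proposition 5.1. Let $X\subset X_0$ be the continuum given by Lemma 5.2. Finite-dimensional separable metric spaces are $C$-spaces, so part 3 holds. In particular $\dim X=\infty$.

Since $X$ is closed in $X_0$, we have $\dim_{\mathbb Z}X\le\dim_{\mathbb S}X\le2$. If $\dim_{\mathbb Z}X\le1$, then $\dim X\le1$, because $K(\mathbb Z,1)=S^1$. This proves part 1.

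By Lemma 2.2(b), $\dim_{\mathbb S}X^n\le2n$. Theorem B now gives part 2. ∎

*Proof of Corollary C.* By the Edwards–Walsh theorem there is a cell-like map $r:Z\to X$ with $\dim Z\le2$. Embed $Z$ in $S^5$ and put $Y=S^5\cup_rX$. The quotient map $S^5\to Y$ is cell-like. The compactum $Y$ contains $X$, so it is infinite-dimensional.

For open $U\subset Y$ there is an exact sequence
$$\pi^6_c(U\setminus X)\to\pi^6_c(U)\to\pi^6_c(U\cap X).$$
The first group vanishes because $U\setminus X$ is homeomorphic to an open subset of $S^5$. The last vanishes by Lemma 2.1. Hence $\dim_{\mathbb S}Y\le5$, and $Y$ is weakly infinite-dimensional by Proposition 4.1. ∎
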